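\documentclass[10pt]{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{mathrsfs}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BB}{\mathscr{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\pt}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ext}{Ext}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The Hochschild Cohomological Dimension of $C^*$-Algebras}
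\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a $C^*$-algebra is nuclear if and only if, in any one positive degree, its Hochschild cohomology vanishes for all dual coefficient modules. Injective von Neumann algebras and amenable discrete groups are characterized in the same way. We also determine which separable $C^*$-algebras have finite cohomological dimension for arbitrary Banach coefficients, and show that $C[0,1]$ has infinite global dimension.
\end{abstract}

\section{Introduction}

Let $A$ be a $C^*$-algebra and $V$ a Banach $A$-bimodule. The first (bounded) Hochschild cohomology group $H^1(A,V)$ is the space of bounded derivations from $A$ to $V$ modulo the inner ones. The higher groups $H^n(A,V)$ are built from bounded multilinear maps, as recalled in Section \ref{def sec}. For $n\geq 1$, one calls $A$ \emph{$n$-amenable} if $H^n(A,V)=0$ for every dual Banach bimodule $V$. By dimension shifting, $n$-amenability implies $(n+1)$-amenability.

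Most of what is known about these groups takes the form of vanishing theorems. Kadison and Sakai \cite{Kadison,Sakai} proved that $H^1(M,M)=0$ for every von Neumann algebra $M$, and the same conclusion in all higher degrees has recently been announced \cite{OpenAI}. Lorentz and Willett \cite{LW} proved that $H^1(A,A)=0$ when $A$ is the uniform Roe algebra of a bounded geometry metric space, and asked about higher degrees; see \cite{Lorentz,Manuilov} for subsequent work, including work with other coefficients.

Once the coefficients are allowed to vary, the first cohomology group detects structure: Connes \cite{Connes78} and Haagerup \cite{Haagerup83} showed that a $C^*$-algebra is $1$-amenable if and only if it is nuclear. It is then a basic problem to identify the $n$-amenable $C^*$-algebras for $n\geq 2$. Higher amenability has been studied by Effros and Kishimoto \cite{EK}, by Paterson \cite{Paterson}, and, in terms of the \emph{weak bidimension}, by Selivanov \cite{Selivanov}. For general Banach algebras it really does depend on $n$: the upper triangular $2\times 2$ matrices are $2$-amenable and not $1$-amenable. For $C^*$-algebras, as far as we know, the problem was open even for $n=2$.

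Our main theorem solves it in all degrees. No separability is assumed.

\begin{theorem}\label{main}
Let $n\geq 1$.
\begin{enumerate}[(a)]
\item A $C^*$-algebra is $n$-amenable if and only if it is nuclear.
\item A von Neumann algebra $M$ satisfies $H^n(M,V)=0$ for every dual normal bimodule $V$ if and only if it is injective.
\end{enumerate}
\end{theorem}

Thus the weak bidimension of a $C^*$-algebra is either zero or infinite. The proof also applies to bounded cohomology of groups.

\begin{theorem}\label{group the}
Let $n\geq 1$. A discrete group $G$ satisfies $H^n_b(G,W)=0$ for every dual Banach $G$-module $W$ if and only if it is amenable.
\end{theorem}

For $n=1$ this is Johnson's theorem \cite{Johnson}. The best earlier result we know of covers $n\leq 3$; it combines work of Monod \cite{Monod} with the theorem of Gaboriau and Lyons \cite{GL}.

One can also allow coefficients that are not dual spaces. The \emph{bidimension} of $A$ is the supremum of those $n$ for which $H^n(A,V)\neq 0$ for some Banach bimodule $V$. The \emph{global dimension} is defined in the same way, using only the bimodules $\BB(E,F)$ of operators between left Banach modules. Computing these numbers for familiar algebras such as $C[0,1]$ is an old problem in Helemskii's homology theory \cite{Helemskii,Helemskii31}. Both are at least two for infinite-dimensional commutative, and more generally liminal, $C^*$-algebras \cite{Helemskii,Lykova}, and Moran \cite{Moran} found non-metrizable compact spaces $K$ for which $C(K)$ has infinite global dimension. (For the different, `strict', dimension of $C(K)$, see \cite{Kurmakaeva}.) We prove the following two results.

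\begin{theorem}\label{global the}
Let $A$ be a $C^*$-algebra containing a self-adjoint element with uncountable spectrum. Then $A$ has a representation on a Hilbert space $\HH$ such that for every $n\geq 1$ there is a left Banach module $F$ with $H^n(A,\BB(\HH,F))\neq 0$. In particular, $C[0,1]$ has infinite global dimension.
\end{theorem}

\begin{theorem}\label{sep the}
Let $A$ be a separable $C^*$-algebra and let $n\geq 3$. Then $H^n(A,V)=0$ for every Banach bimodule $V$ if and only if there is a finite chain of closed ideals
\begin{equation}\label{chain}
0=I_0\subseteq I_1\subseteq\cdots\subseteq I_m=A
\end{equation}
in which each $I_{j+1}/I_j$ is a $c_0$-direct sum of full matrix algebras.
\end{theorem}

With the lower bound of \cite{Lykova}, this computes the bidimension of every separable $C^*$-algebra. It is zero in the finite-dimensional case, two for the other algebras admitting a chain as in line \eqref{chain}, and infinite for all the rest, the compact operators on $\ell^2$ included.

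Let us spell out what these results say about uniform Roe algebras. The algebra $C^*_u(X)$ is nuclear exactly when $X$ has property A \cite[Theorem 5.5.7]{BO}. If $X$ is infinite, then its subalgebra $\ell^\infty(X)$ contains a self-adjoint element with spectrum $[0,1]$. This gives the next statement.

\begin{corollary}
Let $X$ be an infinite bounded geometry metric space, and let $n\geq 1$. Then $H^n(C^*_u(X),V)$ vanishes for all dual bimodules $V$ if and only if $X$ has property A. It never vanishes for all Banach bimodules. \qed
\end{corollary}

All of our non-vanishing results come from one obstruction, which we prove in Section \ref{ramsey sec} using Ramsey's theorem and the noncommutative Grothendieck inequality. For Theorem \ref{main} we apply it along the path of a random walk on a unitary group. The coefficient module is a multilinear version of the one used by Connes \cite{Connes78} in degree one. Restricting cochains to tuples lying along a path is in the spirit of the aligned chains of Bucher and Monod \cite{BM}.

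Our coefficient modules are spaces of tensors or of multilinear maps, and so we obtain no examples with $H^n(A,A)\neq 0$. It would be interesting to know whether, in Theorem \ref{main}(b), it is enough to consider coefficients in von Neumann algebras containing $M$.

\section{Definitions and background}\label{def sec}

This section fixes notation, introduces the cocycle that we use throughout, and records the classical theorems that we need.

We write $\BB(\HH)$ for the bounded operators on a Hilbert space $\HH$, $\UU(B)$ for the unitary group of a unital $C^*$-algebra $B$, and $\pt$ for the projective tensor product of Banach spaces. Expectations of random variables are denoted $\E$.

\begin{definition}[Hochschild cohomology]
Let $V$ be a Banach bimodule over a $C^*$-algebra $A$. Let $C^n(A,V)$ be the space of bounded $n$-linear maps $A^n\to V$, with $C^0(A,V)=V$. For $\psi\in C^{n-1}(A,V)$ put
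\begin{align*}
(\partial\psi)(a_1,\dots,a_n):={}&a_1\psi(a_2,\dots,a_n)+\sum_{i=1}^{n-1}(-1)^i\psi(a_1,\dots,a_ia_{i+1},\dots,a_n)\\
&+(-1)^n\psi(a_1,\dots,a_{n-1})a_n.
\end{align*}
The cohomology of this complex is $H^*(A,V)$. A bimodule is \emph{dual} if it is the dual of a Banach bimodule. A dual bimodule $V$ over a von Neumann algebra is \emph{normal} if $a\mapsto av$ and $a\mapsto va$ are ultraweak to weak-$*$ continuous for each $v\in V$.
\end{definition}

Let $A^+$ be $A$ with a new unit adjoined, acting as the identity on $V$. It is standard that $H^n(A^+,V)\cong H^n(A,V)$; see \cite{Johnson,Helemskii}.

Now let $B$ be a unital $C^*$-algebra and $V$ a unital bimodule. For $\psi\in C^k(B,V)$ and $x_0,\dots,x_k\in\UU(B)$, define
$$
\widetilde\psi(x_0,\dots,x_k):=x_0\,\psi(x_0^*x_1,\dots,x_{k-1}^*x_k)\,x_k^*.
$$
This function is bounded by $\norm{\psi}$. With a hat denoting omission, direct substitution gives
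\begin{equation}\label{homog}
\begin{split}
\widetilde\psi(gx_0,\dots,gx_k)&=g\,\widetilde\psi(x_0,\dots,x_k)\,g^*\qquad (g\in\UU(B)),\\
\widetilde{\partial\psi}(x_0,\dots,x_{k+1})&=\sum_{i=0}^{k+1}(-1)^i\,\widetilde\psi(x_0,\dots,\widehat{x_i},\dots,x_{k+1}).
\end{split}
\end{equation}

\begin{definition}[universal cocycle]\label{univ}
Make $B^{\pt(n+1)}$ a bimodule using the outer factors. Let $\Omega^n(B)$ be the intersection of the kernels of the $n$ maps that multiply two adjacent factors; this is a closed sub-bimodule. Put $\delta(a):=a\otimes 1-1\otimes a$, and define
$$
\phi\in C^n(B,\Omega^n(B)),\qquad \phi(a_1,\dots,a_n):=\delta(a_1)\cdots\delta(a_n),
$$
where $(b_0\otimes\dots\otimes b_p)(c_0\otimes\dots\otimes c_q):=b_0\otimes\dots\otimes b_pc_0\otimes\dots\otimes c_q$. As $\delta$ is a derivation, $\partial\phi=0$.
\end{definition}

Suppose that $B$ is unitally represented on $\HH$; we suppress such representations from the notation. For $t=(t_1,\dots,t_n)\in\BB(\HH)^n$, the formula
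$$
(b_0\otimes\dots\otimes b_n)[t]:=b_0t_1b_1\cdots t_nb_n
$$
defines a bimodule map $y\mapsto y[t]$ from $B^{\pt(n+1)}$ to $\BB(\HH)$, of norm at most $\prod\norm{t_i}$. If $y\in\Omega^n(B)$ and some $t_i$ equals $1$, then $y[t]=0$. Moreover,
\begin{equation}\label{phi form}
\widetilde\phi(x_0,\dots,x_n)[t]=\prod_{i=1}^n\big(x_it_ix_i^*-x_{i-1}t_ix_{i-1}^*\big),
\end{equation}
with the factors in order of increasing $i$.

The next theorem collects results of Johnson, Kadison, Ringrose, Connes, Choi, Effros, and Haagerup. See \cite[Chapter 9]{BO} for (a), \cite{Johnson,JKR,Connes76,Haagerup83} for (b), and \cite{JKR} or \cite[Theorem 3.3.1]{SS} for (c).

\begin{theorem}\label{classical}
Let $A$ be a $C^*$-algebra, $M$ a von Neumann algebra, and $n\geq 1$.
\begin{enumerate}[(a)]
\item $A$ is nuclear if and only if $A^{**}$ is injective.
\item If $A$ is nuclear, then it is $n$-amenable. If $M$ is injective, then $H^n(M,V)=0$ for every dual normal bimodule $V$.
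\item If $V$ is a dual normal $A^{**}$-bimodule, then $H^n(A,V)\cong H^n(A^{**},V)$. \qed
\end{enumerate}
\end{theorem}

We also need the noncommutative Grothendieck inequality of Pisier and Haagerup, in the form given in \cite{HaagerupG}.

\begin{theorem}\label{groth}
For any bounded bilinear form $\beta$ on a $C^*$-algebra there are states $\varphi_1,\dots,\varphi_4$ such that, for all $a$ and $b$,
$$
|\beta(a,b)|\leq\norm{\beta}\big(\varphi_1(a^*a)+\varphi_2(aa^*)\big)^{1/2}\big(\varphi_3(b^*b)+\varphi_4(bb^*)\big)^{1/2}.
$$
\end{theorem}

\section{Testing cocycles on interlaced tuples}\label{ramsey sec}

Here we prove the obstruction on which the rest of the paper depends. From now on we fix $n\geq 1$ and put
$$
\epsilon:=(10\,n\cdot n!)^{-2}.
$$

\begin{definition}[primitive]\label{prim}
Let $u$ be a unitary representation of a group $G$ on $\HH$, and let $\omega$ be a state on $\BB(\HH)$. For $g_0,\dots,g_n\in G$ define an $n$-linear form on $\BB(\HH)$ by
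$$
\Phi(g_0,\dots,g_n)(t):=\omega\Big(\prod_{i=1}^n\big(u_{g_i}t_iu_{g_i}^*-u_{g_{i-1}}t_iu_{g_{i-1}}^*\big)\Big).
$$
Let $W$ be the Banach space of bounded $n$-linear forms on $\BB(\HH)$ that vanish whenever one of the arguments is $1$. A \emph{primitive} for $(u,\omega)$ is a bounded function $\Psi:G^n\to W$ such that
$$
\sum_{i=0}^n(-1)^i\,\Psi(g_0,\dots,\widehat{g_i},\dots,g_n)=\Phi(g_0,\dots,g_n)
$$
for all $g_0,\dots,g_n$. We write $\norm{\Psi}$ for its supremum norm.
\end{definition}

An \emph{interlaced tuple} in $\{1,\dots,L\}$ is an increasing sequence of $2n+1$ elements, labelled as
$$
k_0<c_1<k_1<\dots<c_n<k_n.
$$
In the next statement, one should picture $x_1,\dots,x_L$ as a path, and $h_c$ as a step function that jumps from $0$ to $1$ at time $c$. The assertion is that a primitive, evaluated on a stretch of the path, must sometimes notice a jump outside that stretch.

\begin{proposition}\label{obstruction}
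For every $C>0$ there is $L=L(n,C)\in\N$ with the following property. Let $\Psi$ be a primitive for some pair $(u,\omega)$, with $\norm{\Psi}\leq C$. Let $x_1,\dots,x_L$ be random elements of $G$, and $h_1,\dots,h_L$ random positive contractions on $\HH$. Then the following three conditions cannot all hold.
\begin{enumerate}[(i)]
\item $\E\,\omega(u_{x_k}h_cu_{x_k}^*)\leq\epsilon$ whenever $k<c$, and $\E\,\omega(u_{x_k}(1-h_c)u_{x_k}^*)\leq\epsilon$ whenever $k>c$.
\item $|\E\,\Psi(x_{k_0},\dots,x_{k_{n-1}})(t)|\leq\epsilon$ for every interlaced tuple and every reordering $t$ of $(h_{c_1},\dots,h_{c_n})$.
\item $|\E\,\Psi(x_{k_1},\dots,x_{k_n})(t)|\leq\epsilon$ for every interlaced tuple and every reordering $t$ of $(h_{c_1},\dots,h_{c_n})$.
\end{enumerate}
\end{proposition}

We assume here that the scalar functions being integrated are measurable. In each application, either the probability space is finite, or it is a compact group on which these functions are continuous.

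The proof uses a lemma on antisymmetric forms. It is a variant of the classical use of the Hilbert matrix to show that triangular truncation is unbounded \cite{KP}.

\begin{lemma}\label{anti lem}
For each integer $R\geq 3$ there are positive weights $(w_{cd})_{1\leq c<d\leq R}$ with sum one such that
$$
\Big|\sum_{c<d}w_{cd}\,\beta(a_c,a_d)\Big|\leq\frac{\pi\norm{\beta}}{\log R-1}
$$
for every bounded antisymmetric bilinear form $\beta$ on a $C^*$-algebra and all contractions $a_1,\dots,a_R$.
\end{lemma}

\begin{proof}
By Theorem \ref{groth}, there are vectors $\xi_c$ and $\zeta_d$ in a Hilbert space such that $\beta(a_c,a_d)=\langle\xi_c,\zeta_d\rangle$, $\norm{\xi_c}\leq\sqrt2\norm{\beta}$, and $\norm{\zeta_d}\leq\sqrt2$. Hilbert's inequality says that the matrix with zero diagonal and off-diagonal entries $1/(d-c)$ has norm at most $\pi$. Hence
$$
2\Big|\sum_{c<d}\frac{\beta(a_c,a_d)}{d-c}\Big|=\Big|\sum_{c\neq d}\frac{\langle\xi_c,\zeta_d\rangle}{d-c}\Big|\leq 2\pi R\norm{\beta}.
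$$
As $\sum_{c<d}1/(d-c)=\sum_{j=1}^R(R-j)/j\geq R(\log R-1)$, we may take $w_{cd}$ proportional to $1/(d-c)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{obstruction}]
Choose $R\geq 3$ with $\pi\,n!\,C/(\log R-1)\leq\epsilon$. Partition the closed disk of radius $n!\,C$ in $\C$ into finitely many, say $Q$, sets of diameter at most $\epsilon$. By Ramsey's theorem, there is $L$ such that any coloring of the $2n$-element subsets of $\{1,\dots,L\}$ with $Q^{n-1}$ colors has a homogeneous set of size $R+2n-2$. Suppose that (i), (ii) and (iii) hold for this $L$.

For indices $l_1<\dots<l_n$, define a random alternating form of norm at most $n!\,C$ by
$$
\beta_{l_1,\dots,l_n}(t_1,\dots,t_n):=\sum_{\sigma\in S_n}\sgn(\sigma)\,\Psi(x_{l_1},\dots,x_{l_n})(t_{\sigma(1)},\dots,t_{\sigma(n)}).
$$
For an interlaced tuple and $0\leq i\leq n$, put
\begin{equation}\label{faces}
F_i:=\E\,\beta_{k_0,\dots,\widehat{k_i},\dots,k_n}(h_{c_1},\dots,h_{c_n}).
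\end{equation}
We first show that every interlaced tuple satisfies
\begin{equation}\label{big}
\Big|1-\sum_{i=0}^n(-1)^iF_i\Big|\leq\frac15.
\end{equation}
Write $\norm{a}_\omega:=\omega(a^*a)^{1/2}$ and $a_{k,c}:=u_{x_k}h_cu_{x_k}^*$. As $a^2\leq a$ for a positive contraction $a$, condition (i) gives $\E\norm{a_{k,c}}_\omega\leq\sqrt\epsilon$ for $k<c$, and $\E\norm{1-a_{k,c}}_\omega\leq\sqrt\epsilon$ for $k>c$. Fix $\sigma\in S_n$, and consider the contractions
$$
d_i:=a_{k_i,c_{\sigma(i)}}-a_{k_{i-1},c_{\sigma(i)}}.
$$
Let $\lambda_i$ be $1$ if $\sigma(i)=i$, and $0$ otherwise. Then $\E\norm{d_i-\lambda_i}_\omega\leq2\sqrt\epsilon$. We have
$$
\omega(d_1\cdots d_n)-\lambda_1\cdots\lambda_n=\sum_{i=1}^n\omega\big(d_1\cdots d_{i-1}(d_i-\lambda_i)\big)\lambda_{i+1}\cdots\lambda_n.
$$
By the Cauchy--Schwarz inequality, $\E\,\omega(d_1\cdots d_n)$ is therefore within $2n\sqrt\epsilon$ of $1$ if $\sigma$ is the identity, and within $2n\sqrt\epsilon$ of $0$ otherwise. As $\Psi$ is a primitive, $\sum_i(-1)^iF_i$ is the signed sum of these $n!$ expectations. This proves line \eqref{big}.

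Conditions (ii) and (iii) give $|F_n|\leq n!\,\epsilon$ and $|F_0|\leq n!\,\epsilon$ for every interlaced tuple. It remains to find one tuple for which the other terms are small too. For $0<i<n$, the formula in line \eqref{faces} does not involve $k_i$. It thus defines a function $F_i$ on all $2n$-element subsets of $\{1,\dots,L\}$, where we label such a subset as
$$
k_0<c_1<\dots<k_{i-1}<c_i<c_{i+1}<k_{i+1}<\dots<c_n<k_n.
$$
Color each subset by recording which pieces of the disk contain the values of $F_1,\dots,F_{n-1}$, and let $S$ be a homogeneous set of size $R+2n-2$.

Fix $0<i<n$. Take the indices preceding $c_i$ to be the first $2i-1$ elements of $S$, and those following $c_{i+1}$ to be the last $2(n-i)-1$ elements. Let $c_i<c_{i+1}$ range over the remaining $R$ elements. At each point of the probability space, the integrand in line \eqref{faces} is then the value at $(h_{c_i},h_{c_{i+1}})$ of a single antisymmetric bilinear form of norm at most $n!\,C$. Applying Lemma \ref{anti lem} and integrating, we see that a convex combination of values of $F_i$ on subsets of $S$ has modulus at most $\epsilon$. By homogeneity, $|F_i|\leq2\epsilon$ on all $2n$-element subsets of $S$.

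As $|S|\geq 2n+1$, there is an interlaced tuple in $S$. It satisfies
$$
\sum_{i=0}^n|F_i|\leq 2\,n!\,\epsilon+2(n-1)\epsilon<\frac15,
$$
which contradicts line \eqref{big}.
\end{proof}

\section{Proof of the main theorem}\label{main sec}

We now show that a spectral gap rules out equivariant primitives, and deduce Theorems \ref{group the} and \ref{main}.

Say that a unitary representation $v$ of a group $G$ on $\HH$ \emph{has a gap} if there are $g_1,\dots,g_m\in G$ with
$$
\Big\|\frac1m\sum_{j=1}^m v_{g_j}\otimes\overline{v_{g_j}}\Big\|<1 .
$$
We identify $\HH\otimes\overline\HH$ with the Hilbert--Schmidt operators, so that $v_g\otimes\overline{v_g}$ is conjugation by $v_g$. The first lemma converts a gap into a kind of paradoxical decomposition, using the Powers--St{\o}rmer inequality much as in \cite{Connes76}.

\begin{lemma}\label{paradox}
Suppose that $v$ has a gap, and let $\eta>0$. There are $g_1,\dots,g_m\in G$ and positive contractions $f_1,\dots,f_m\in\BB(\HH)$ such that, with $f_j':=v_{g_j}^*(1-f_j)v_{g_j}$,
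$$
\Big\|\frac1m\sum_{j=1}^m f_j\Big\|+\Big\|\frac1m\sum_{j=1}^m f_j'\Big\|\leq\eta.
$$
\end{lemma}

\begin{proof}
Replacing the list that witnesses the gap by the list of all its products of some large length, we may assume that $\|\frac1m\sum_j v_{g_j}\otimes\overline{v_{g_j}}\|\leq\eta$. For an $m$-tuple $f$ of positive contractions, and positive operators $\rho,\sigma$ of trace one, put
$$
\Theta(f;\rho,\sigma):=\frac1m\sum_{j=1}^m\big(\Tr(\rho f_j)+\Tr(\sigma f_j')\big).
$$
Given $\rho$ and $\sigma$, write $\sigma_j:=v_{g_j}\sigma v_{g_j}^*$, and let $f_j$ be the support projection of $(\sigma_j-\rho)_+$. The Powers--St{\o}rmer inequality $\|\sigma_j^{1/2}-\rho^{1/2}\|_2^2\leq\|\sigma_j-\rho\|_1$ \cite[Lemma 4.1]{PS} gives
$$
\Tr(\rho f_j)+\Tr(\sigma f_j')=1-\tfrac12\norm{\sigma_j-\rho}_1\leq\Tr\big(\rho^{1/2}v_{g_j}\sigma^{1/2}v_{g_j}^*\big).
$$
Averaging over $j$, we get $\Theta(f;\rho,\sigma)\leq\eta$ for this $f$.

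The tuples $f$ form an ultraweakly compact convex set. The function $\Theta$ is affine and continuous in $f$, and affine in $(\rho,\sigma)$. By the minimax theorem, a single $f$ satisfies $\Theta(f;\rho,\sigma)\leq\eta$ for all $(\rho,\sigma)$. Taking the supremum over $\rho$ and $\sigma$ gives the result.
\end{proof}

\begin{proposition}\label{equivariant}
Let $u$ and $v$ be commuting unitary representations of a group $G$ on $\HH$, and write $\alpha_g(a):=v_gav_g^*$. Suppose that $v$ has a gap, and that $\omega$ is a state on $\BB(\HH)$ with $\omega(u_gv_g)=1$ for all $g\in G$. Then
\begin{equation}\label{switch}
\omega(u_gau_g^*)=\omega(\alpha_g^{-1}(a))\qquad(g\in G,\ a\in\BB(\HH)),
\end{equation}
and no primitive $\Psi$ for $(u,\omega)$ satisfies the identity
\begin{equation}\label{equiv}
\Psi(gg_1,\dots,gg_n)(t_1,\dots,t_n)=\Psi(g_1,\dots,g_n)\big(\alpha_g^{-1}(t_1),\dots,\alpha_g^{-1}(t_n)\big).
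\end{equation}
\end{proposition}

\begin{proof}
A state taking the value $1$ on a unitary is invariant under conjugation by that unitary. Applying this to $u_gv_g$ gives line \eqref{switch}.

Suppose that $\Psi$ is a primitive satisfying line \eqref{equiv}. Let $C:=\max\{1,\norm{\Psi}\}$, let $L:=L(n,C)$, and apply Lemma \ref{paradox} with $\eta:=\epsilon/C$. Let $j_1,\dots,j_L$ be independent and uniformly distributed in $\{1,\dots,m\}$. Let $x_0$ be the identity of $G$, and put
$$
x_k:=g_{j_1}\cdots g_{j_k},\qquad h_c:=\alpha_{x_{c-1}}(f_{j_c}),\qquad\text{so that}\qquad 1-h_c=\alpha_{x_c}(f'_{j_c}).
$$
We check the three conditions of Proposition \ref{obstruction}.

If $k<c$, then line \eqref{switch} gives $\omega(u_{x_k}h_cu_{x_k}^*)=\omega(\alpha_{x_k^{-1}x_{c-1}}(f_{j_c}))$. The element $x_k^{-1}x_{c-1}$ does not depend on $j_c$, so the average of this over $j_c$ is at most $\eta$. If $k>c$, then $\omega(u_{x_k}(1-h_c)u_{x_k}^*)=\omega(\alpha_{x_k^{-1}x_c}(f'_{j_c}))$. The element $x_k^{-1}x_c$ does not depend on $j_c$, so we get the same bound. This proves (i).

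In the expression in (ii), everything other than the argument $h_{c_n}$ depends only on the $j_l$ with $l<c_n$. The average of $h_{c_n}$ over $j_{c_n}$ has norm at most $\eta$. By linearity in that argument, the expectation has modulus at most $C\eta=\epsilon$.

For (iii), write $c=c_1$. As the values of $\Psi$ lie in $W$, we may replace the argument $h_c$ by $h_c-1$. Now use line \eqref{equiv} to translate by $x_c^{-1}$. The group elements become $x_c^{-1}x_{k_1},\dots,x_c^{-1}x_{k_n}$, and the operators become a reordering of
$$
-f'_{j_c},\quad \alpha_{x_c^{-1}x_{c_2-1}}(f_{j_{c_2}}),\quad\dots,\quad\alpha_{x_c^{-1}x_{c_n-1}}(f_{j_{c_n}}).
$$
Everything other than $f'_{j_c}$ now depends only on the $j_l$ with $l>c$. Averaging over $j_c$ again gives the bound $C\eta=\epsilon$.

So all three conditions hold, contradicting Proposition \ref{obstruction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{group the}]
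Vanishing for amenable groups is due to Johnson \cite{Johnson}. Suppose that $G$ is not amenable. Let $u$ and $v$ be the left and right regular representations on $\ell^2(G)$, and let $\omega$ be the vector state of the Dirac mass at the identity. Then $\omega(u_gv_g)=1$. As $v\otimes\overline v$ is a multiple of the regular representation, Kesten's criterion \cite[Theorem 2.6.8]{BO} shows that $v$ has a gap.

Let $G$ act on the space $W$ of Definition \ref{prim} by composing with $\alpha_g^{-1}$ in each argument. Then $W$ is a weak-$*$ closed submodule of $(\BB(\ell^2(G))^{\pt n})^*$, and so is a dual Banach $G$-module. Recall that $H_b^*(G,W)$ is the cohomology of the complex of bounded equivariant functions $G^{*+1}\to W$, whose differential is the alternating sum of omissions. The function $\Phi$ is equivariant by line \eqref{switch}, and is a cocycle by lines \eqref{homog} and \eqref{phi form}. Proposition \ref{equivariant} says that it is not a coboundary.
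\end{proof}

To use Proposition \ref{equivariant} for von Neumann algebras, we need the following consequence of Connes' work, due in this generality to Haagerup \cite[Lemma 2.2]{HaagerupI}.

\begin{theorem}\label{haag}
Let $P$ be a finite von Neumann algebra that is not injective. There are a non-zero central projection $z\in P$ and unitaries $g_1,\dots,g_m\in\UU(zP)$ with $\|\sum_j g_j\otimes\overline{g_j}\|_{\min}<m$. \qed
\end{theorem}

\begin{lemma}\label{vn lem}
Let $M$ be a von Neumann algebra that is not injective. There are a unital normal representation of $M$ on a Hilbert space $\HH$, a group $G$, a homomorphism $u:G\to\UU(M)$, a unitary representation $v$ of $G$ on $\HH$, and a state $\omega$ on $\BB(\HH)$, such that $v$ commutes with $M$, $v$ has a gap, and $\omega(u_gv_g)=1$ for all $g\in G$.
\end{lemma}

\begin{proof}
The representation need not be faithful, so we may pass to a direct summand and assume that $M$ is either finite or properly infinite. In the first case put $N:=M$. In the second, Takesaki duality \cite{Takesaki} lets us write $M=N\rtimes_\theta\R$ with $N$ semifinite. Crossed products by $\R$ preserve injectivity \cite[Section 6]{Connes76}, so in both cases $N$ is semifinite and not injective.

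Let $\tau$ be a faithful normal semifinite trace on $N$. The projections $p$ of finite trace form a net increasing to $1$. If all the corners $pNp$ were injective, then a point-ultraweak cluster point of the compressions by $p$ followed by conditional expectations onto $pNp$ would show that $N$ is injective. So some such corner is not injective. By Theorem \ref{haag}, after shrinking $p$ and rescaling $\tau$, we have $\tau(p)=1$, and $G:=\UU(pNp)$ contains elements $g_1,\dots,g_m$ with $\|\sum_j g_j\otimes\overline{g_j}\|_{\min}<m$.

Put $u_g:=g+(1-p)\in N$. Let $N$ act on $\HH_0:=L^2(N,\tau)p$ by left multiplication, and put $v_g\zeta:=\zeta g^*$ for $\zeta\in\HH_0$. Then $v$ commutes with $N$. It is the restriction of a $*$-representation of the conjugate algebra of $pNp$, so it has a gap. The unit vector $p\in\HH_0$ is fixed by each $u_gv_g$, which finishes the proof if $M=N$.

In the other case, represent $M$ on $\HH:=L^2(\R,\HH_0)$ by restricting its regular representation on $L^2(\R,L^2(N,\tau))$. Thus $\R$ acts by translations, and $a\in N$ acts by $(a\xi)(s)=\theta_{-s}(a)\xi(s)$. Let $v$ act pointwise; it commutes with $M$ and still has a gap. For $r>0$ let $\xi_r:=r^{-1/2}\chi_{[0,r]}\otimes p$. These are unit vectors, and
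$$
\langle u_gv_g\xi_r,\xi_r\rangle=\frac1r\int_0^r\tau\big(p\,\theta_{-s}(u_g)\,g^*\big)\,ds\longrightarrow\tau(gg^*)=1
$$
as $r\to0$. Take $\omega$ to be a weak-$*$ cluster point of the corresponding vector states.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{classical}, both parts will follow once we show that a non-injective von Neumann algebra $M$ has a dual normal bimodule $V$ with $H^n(M,V)\neq0$.

Take $\HH$, $G$, $u$, $v$ and $\omega$ from Lemma \ref{vn lem}, and let $\alpha_g$ be conjugation by $v_g$. Let $V$ consist of the bounded $n$-linear maps $T:\BB(\HH)^n\to\BB(\HH)$ that vanish whenever one of the arguments is $1$, and that satisfy
$$
T(\alpha_g(t_1),\dots,\alpha_g(t_n))=\alpha_g(T(t_1,\dots,t_n))\qquad(g\in G).
$$
As $v$ commutes with $M$, the formula $(aTb)(t):=aT(t)b$ makes $V$ an $M$-bimodule. Let $Y$ be the set of $n$-tuples of contractions on $\HH$. Restriction to $Y$ identifies $V$ with an ultraweakly closed sub-bimodule of the von Neumann algebra $\ell^\infty(Y,\BB(\HH))$, in which $M$ is normally represented by constant functions. Hence $V$ is a dual normal bimodule.

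The formula $y\mapsto(t\mapsto y[t])$ defines a contractive bimodule map $\Omega^n(M)\to V$. Composing it with the cocycle of Definition \ref{univ} gives a cocycle $\phi_V\in C^n(M,V)$; explicitly,
$$
\phi_V(a_1,\dots,a_n)(t)=(a_1t_1-t_1a_1)\cdots(a_nt_n-t_na_n).
$$
Suppose that $\phi_V=\partial\psi$ for some $\psi\in C^{n-1}(M,V)$, and define
$$
\Psi(g_1,\dots,g_n)(t):=\omega\big(\widetilde\psi(u_{g_1},\dots,u_{g_n})(t)\big).
$$
By lines \eqref{homog} and \eqref{phi form}, this is a primitive for $(u,\omega)$. Write $T:=\widetilde\psi(u_{g_1},\dots,u_{g_n})$. Lines \eqref{homog} and \eqref{switch} and the definition of $V$ give
$$
\Psi(gg_1,\dots,gg_n)(t)=\omega\big(u_gT(t)u_g^*\big)=\omega\big(T(\alpha_g^{-1}(t_1),\dots,\alpha_g^{-1}(t_n))\big).
$$
So $\Psi$ satisfies line \eqref{equiv}, contradicting Proposition \ref{equivariant}. Hence $\phi_V$ defines a non-zero class in $H^n(M,V)$.
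\end{proof}

\section{Coefficients in arbitrary Banach modules}

In this last section we prove Theorems \ref{global the} and \ref{sep the}. There is no longer a spectral gap to use. Instead, we take each $h_c$ to be the complement of a finite rank projection, chosen after all the data preceding time $c$.

\begin{proof}[Proof of Theorem \ref{global the}]
Let $B:=A^+$, and let $D\subseteq B$ be the unital commutative $C^*$-algebra generated by a self-adjoint element with uncountable spectrum. The spectrum of $D$ contains a Cantor set $\Delta$; fix a non-atomic probability measure $\mu$ on $\Delta$. As $L^\infty(\Delta,\mu)$ is injective, the restriction map $D\to L^\infty(\Delta,\mu)$ extends to a unital completely positive map $\theta$ on $B$, which is automatically a $D$-bimodule map. Let $\HH$ be the GNS space of the state $b\mapsto\int\theta(b)\,d\mu$, let $\xi$ be the cyclic vector, and let $\omega$ be its vector state.

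For $b\in B$ and $f\in D$ we have $\norm{bf\xi}^2=\int|f|^2\theta(b^*b)\,d\mu$. Hence the operators $b\xi\mapsto bf\xi$ depend only on $f|_\Delta$, and define a $*$-representation of $C(\Delta)$ commuting with $B$. Let $q_Z$ be the projection corresponding to a clopen set $Z\subseteq\Delta$. Then $\norm{q_Zb\xi}^2\leq\norm{b}^2\mu(Z)$, so $q_Z\to0$ strongly as $\mu(Z)\to0$.

Let $F\subseteq B^{\pt n}\pt\HH$ be the intersection of the kernels of the $n$ maps that multiply adjacent factors, the last of these being the action of $B$ on $\HH$. This is a left Banach module. As in Section \ref{def sec}, put
$$
(b_1\otimes\dots\otimes b_n\otimes\zeta)[t]:=b_1t_1\cdots b_nt_n\zeta,
$$
and note that $y[t]=0$ if $y\in F$ and some $t_i$ is $1$. Letting the last tensor factor act on $\HH$ gives a contractive bimodule map $\Omega^n(B)\to\BB(\HH,F)$. Suppose for contradiction that the image of $\phi$ under this map equals $\partial\psi$. By lines \eqref{homog} and \eqref{phi form},
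$$
\Psi(g_1,\dots,g_n)(t):=\big\langle\big(\widetilde\psi(g_1,\dots,g_n)\xi\big)[t],\xi\big\rangle
$$
is a primitive for $\omega$ and the representation of $G:=\UU(D)$ on $\HH$. Put $C:=\max\{1,\norm{\psi}\}$, $L:=L(n,C)$, and $\eta:=\epsilon/C$.

For $c=1,\dots,L$ in turn, we choose a finite rank projection $p_c$, a finite clopen partition $\PP_c$ of $\Delta$, and a random unitary $w_c\in D$ taking finitely many values. We then put $h_c:=1-p_c$ and $x_c:=w_1\cdots w_c$.

Suppose that the choices before time $c$ have been made. The finite rank projections $p$ that commute with all the $q_Z$ for $Z\in\PP_1\cup\dots\cup\PP_{c-1}$ form a net increasing to $1$. Along this net, $y[t_1,\dots,1-p,\dots,t_n]\to0$ in norm for each fixed $y\in F$ and fixed operators $t_i$: this is clear for elementary tensors, and follows in general by approximation. The instances of condition (ii) of Proposition \ref{obstruction} with $c_n=c$ involve only finitely many $y$ and $t_i$, all already chosen. We may therefore take $p_c$ in the net so that these instances hold, and so that the range of $p_c$ contains all values of $x_k^*\xi$ for $k<c$.

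Next choose $\PP_c$ so fine that $\norm{q_Zp_c}\leq\eta$ for all $Z\in\PP_c$. For each choice of signs $(s_Z)_{Z\in\PP_c}$, use Tietze's theorem and exponentiation to fix a unitary in $D$ that equals $s_Z$ on each $Z$. Let $w_c$ be the unitary corresponding to uniformly random signs, independent of the earlier ones. Then
\begin{equation}\label{signs}
w_c^*\zeta=\sum_{Z\in\PP_c}s_Zq_Z\zeta\qquad(\zeta\in D\xi).
\end{equation}

Condition (ii) and the first half of condition (i) hold by construction. For the rest, fix $c$ and condition on all the $w_l$ with $l\neq c$. For $k>c$ we have $x_k^*\xi=w_c^*\zeta_k$, where $\zeta_k\in D\xi$ is now a fixed unit vector. By line \eqref{signs},
$$
\E\,\omega(x_kp_cx_k^*)=\sum_{Z\in\PP_c}\norm{p_cq_Z\zeta_k}^2\leq\eta^2\sum_{Z\in\PP_c}\norm{q_Z\zeta_k}^2\leq\epsilon,
$$
which completes (i).

For (iii), take an interlaced tuple with $c_1=c$. The operator
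$$
S:=\psi(x_{k_1}^*x_{k_2},\dots,x_{k_{n-1}}^*x_{k_n})\in\BB(\HH,F)
$$
does not depend on $w_c$. Define $\Lambda:F\to\HH$ by $\Lambda y:=y[t]$. We may replace the entry $h_c$ of $t$ by $-p_c$ without changing $\Lambda$. For $Z\in\PP_c$, the projection $q_Z$ commutes with $B$ and with $h_{c_2},\dots,h_{c_n}$, so $\norm{q_Z\Lambda}\leq\norm{q_Zp_c}\leq\eta$. Using line \eqref{signs} again,
$$
\E\,\Psi(x_{k_1},\dots,x_{k_n})(t)=\E\langle\Lambda Sx_{k_n}^*\xi,x_{k_1}^*\xi\rangle=\sum_{Z\in\PP_c}\langle q_Z\Lambda Sq_Z\zeta_{k_n},q_Z\zeta_{k_1}\rangle.
$$
By the Cauchy--Schwarz inequality, this has modulus at most $\eta C=\epsilon$. So (iii) holds too, contradicting Proposition \ref{obstruction}.
\end{proof}

The separable algebras not covered by Theorem \ref{global the} are the scattered ones. We need the following fact about them, which combines \cite{Huruya} with \cite[Lemma 5.1]{Lin}.

\begin{theorem}\label{scattered}
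A separable $C^*$-algebra in which every self-adjoint element has countable spectrum is AF. \qed
\end{theorem}

For a $C^*$-algebra $B$, define closed ideals $J_0\subseteq J_1\subseteq\cdots$ as follows. Put $J_0:=0$, and let $J_{j+1}/J_j$ be the closed ideal of $B/J_j$ generated by the projections $e$ with $e(B/J_j)e=\C e$. Each $J_{j+1}/J_j$ is a $c_0$-direct sum of algebras of compact operators.

\begin{proposition}\label{af prop}
Let $B$ be a separable unital AF algebra with $H^n(B,\Omega^n(B))=0$. Then every irreducible representation of $B$ is finite-dimensional, and $J_L=B$ for some $L\in\N$.
\end{proposition}

\begin{proof}
Write $\phi=\partial\psi$, and put $C:=\max\{1,\norm{\psi}\}$, $L:=L(n,C)$, and $\eta:=\epsilon/C$. Fix an increasing sequence of finite-dimensional unital subalgebras with dense union in $B$. We will select $B_1\subseteq\dots\subseteq B_L$ from this sequence one at a time, starting from $B_0:=\C1$.

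Let $x_1,\dots,x_L$ be independent, with $x_k$ Haar distributed in $\UU(B_k)$. For $l_1<\dots<l_n$ put
$$
y_{l_1,\dots,l_n}:=\E\,\widetilde\psi(x_{l_1},\dots,x_{l_n})\in\Omega^n(B).
$$
This has norm at most $C$, and it commutes with $\UU(B_{l_1})$ by line \eqref{homog} and invariance of Haar measure. We always take $B_c$ so large that each $y_{l_1,\dots,l_n}$ with $l_n<c$ is within $\epsilon$ of an element of $B_c^{\otimes(n+1)}$.

Suppose that $B$ is unitally represented on $\HH$, and let $\xi\in\HH$ be a unit vector with vector state $\omega$. Let $p_c$ be the projection onto $B_c\xi$, put $h_c:=1-p_c$, and put $\omega_k(a):=\E\,\omega(x_kax_k^*)$. Let $\mathcal{A}_k\subseteq\BB(\HH)$ be the $C^*$-algebra generated by $B$ and $p_k,\dots,p_L$. We claim that it is impossible to have
\begin{equation}\label{small}
|\omega_k(ap_ca')|\leq\eta\quad\text{for all $c<k$ and all contractions $a,a'\in\mathcal{A}_k$.}
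\end{equation}

Assume line \eqref{small}, and consider the primitive $\Psi(g_1,\dots,g_n)(t):=\omega(\widetilde\psi(g_1,\dots,g_n)[t])$ on $\UU(B)$. Condition (i) of Proposition \ref{obstruction} holds, because $h_cx_k^*\xi=0$ for $k<c$, and $\omega_k(p_c)\leq\eta$ for $k>c$. For (ii), note that $B_{c_n}\xi$ is invariant under $B_{c_n}$ and under $h_{c_1},\dots,h_{c_{n-1}}$, and is annihilated by $h_{c_n}$. Hence $y[t]\xi=0$ for all $y\in B_{c_n}^{\otimes(n+1)}$, and so $|\omega(y_{k_0,\dots,k_{n-1}}[t])|\leq\epsilon$. For (iii), let $y:=y_{k_1,\dots,k_n}$. As $y$ commutes with $\UU(B_{k_1})$, we have $\omega(y[t])=\omega_{k_1}(y[t])$. Replace the entry $h_{c_1}$ of $t$ by $-p_{c_1}$, and apply line \eqref{small} to elementary tensors. This gives $|\omega(y[t])|\leq\eta\norm{y}\leq\epsilon$. We have contradicted Proposition \ref{obstruction}, which proves the claim.

It remains to arrange line \eqref{small} if either conclusion of the proposition fails.

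Suppose first that $B$ acts irreducibly on an infinite-dimensional space $\HH$, and let $\xi$ be any unit vector. The density operator $\rho_k$ of $\omega_k$ is obtained by projecting the rank one projection onto $\C\xi$ orthogonally onto the Hilbert--Schmidt operators that commute with $B_k$. As $B_k$ runs through our fixed sequence, these subspaces decrease. Their intersection is zero, since no non-zero scalar is Hilbert--Schmidt. So we may take $B_k$ large enough that $\norm{\rho_k}\dim B_{k-1}\leq\eta$. For $c<k$ the rank of $p_c$ is at most $\dim B_{k-1}$, so line \eqref{small} holds.

Suppose next that $J_L\neq B$, and fix an integer $N\geq\eta^{-2}$. Along with $B_k$, we choose mutually orthogonal minimal projections $e_r$ of $B_k$, indexed by the words $r\in\{1,\dots,N\}^k$, with $e_r\notin J_{L-k}$. For $k=0$, take the projection $1$. Given $e_r$ with $r$ of length $k<L$, the corner $e_r(B/J_{L-k-1})e_r$ is infinite-dimensional, as otherwise $e_r$ would lie in $J_{L-k}$. Take $B_{k+1}$ so large that the image of $e_rB_{k+1}e_r$ in this corner has dimension at least $N^2$, for every $r$ of length $k$. When $e_r$ is written as a sum of orthogonal minimal projections of $B_{k+1}$, at least $N$ of them then lie outside $J_{L-k-1}$. Call $N$ such projections $e_{r1},\dots,e_{rN}$.

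Now represent $B$ faithfully on $\HH_0$. For each word $w$ of length $L$, choose a unit vector $\xi_w\in e_w\HH_0$, and put
$$
\HH:=\bigoplus_w\HH_0,\qquad\xi:=N^{-L/2}\bigoplus_w\xi_w.
$$
Fix $c<k$. For a word $r$ of length $k$, let $q_r$ be the projection onto the summands for which $w$ begins with $r$. Then $q_r$ commutes with $B$, and $q_r\xi=e_r\xi$. Hence $q_r$ preserves $B_l\xi$ for $l\geq k$, and so commutes with $\mathcal{A}_k$.

If $b\in B_c$, then $\norm{b\xi_w}$ depends only on the first $c$ letters of $w$, as the corresponding projection is minimal in $B_c$. So $\norm{q_rb\xi}$ does not depend on the last letter of $r$, whence $\norm{q_rb\xi}^2\leq\norm{b\xi}^2/N$. That is, $\norm{q_rp_c}\leq\eta$.

Finally, the distribution of $x_k$ is unchanged on multiplying it on the left by $\sum_r\pm e_r+(1-\sum_re_r)$. Averaging over the signs gives
$$
\omega_k(ap_ca')=\E\sum_r\big\langle aq_rp_ca'x_k^*q_r\xi,\,x_k^*q_r\xi\big\rangle
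$$
for contractions $a,a'\in\mathcal{A}_k$. This has modulus at most $\eta\sum_r\norm{q_r\xi}^2=\eta$, so line \eqref{small} holds in this case as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sep the}]
Put $B:=A^+$. Suppose that $H^n(A,V)=0$ for all Banach bimodules $V$. By Theorems \ref{global the} and \ref{scattered}, $B$ is AF. By Proposition \ref{af prop}, the ideals $J_j$ reach $B$ after finitely many steps, and each $J_{j+1}/J_j$ is a $c_0$-direct sum of matrix algebras. The ideals $I_j:=J_j\cap A$ form a chain as in line \eqref{chain}.

Conversely, take such a chain, and extend it by $I_{m+1}:=B$. We use relative homological algebra of unital Banach modules \cite[Chapter III]{Helemskii}. Thus $H^n(B,V)=\Ext^n(B,V)$, where $\Ext$ is taken over $B$-bimodules, and the admissible exact sequences are those that split as sequences of Banach spaces. Write $I:=I_j$, $I':=I_{j+1}$, and $K:=I'/I$. By the Choi--Effros lifting theorem \cite[Theorem C.3]{BO}, the sequence
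\begin{equation}\label{ses}
0\to I\to I'\to K\to0
\end{equation}
is admissible. By the long exact sequence and induction on $j$, it is enough to show that $\Ext^n(K,V)=0$ for $n\geq3$.

The algebra $B$ is AF, being obtained from AF algebras by finitely many extensions. So $I$ contains orthogonal projections $f_1,f_2,\dots$ whose partial sums form an approximate unit. Averaging over signs shows that, for $a\in I$,
$$
\Big\|\sum_{i=k}^l af_i\otimes f_i\Big\|_{B\pt I}\leq\Big\|a\sum_{i=k}^lf_i\Big\|.
$$
Hence $a\mapsto\sum_iaf_i\otimes f_i$ is a contractive left module map that splits the multiplication map $B\pt I\to I$. Thus $I$ is projective as a left module. The same holds on the right, and for $I'$. Tensoring line \eqref{ses} with itself therefore gives an admissible projective bimodule resolution
$$
0\to I\pt I\to(I\pt I')\oplus(I'\pt I)\to I'\pt I'\to K\pt K\to0.
$$
So $\Ext^n(K\pt K,V)=0$ for $n\geq3$.

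To finish, we recall why $K$ is a bimodule direct summand of $K\pt K$. For $a$ in a sum $K_0$ of finitely many of the matrix summands of $K$, put
$$
\sigma(a):=\int_{\UU(K_0)}ax^*\otimes x\,dx.
$$
This does not depend on $K_0$, and $\sigma$ extends to a contractive $B$-bimodule map $K\to K\pt K$ that splits the multiplication map. Hence $\Ext^n(K,V)=0$ for $n\geq3$.
\end{proof}

\end{document}
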